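\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{subsection}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{Construction}[equation]{Construction}
\newtheorem{Observation}[equation]{Observation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
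\newcommand{\GW}{\mathcal{GW}}
\newcommand{\QF}{\mathrm Q}
\newcommand{\BF}{\mathrm B}
\newcommand{\MT}{\mathsf{MT}}
\newcommand{\sM}{\mathsf M}
\newcommand{\Cob}{\mathbf{Cob}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\grp}{\mathrm{grp}}
\newcommand{\Link}{\mathrm{Link}}
\newcommand{\Proj}{\mathrm{Proj}}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator{\BDiff}{BDiff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Form}{Form}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\hyp}{hyp}
\DeclareMathOperator*{\colim}{colim}

\title[Grothendieck-Witt Theory and Odd Dimensional Manifolds]{Grothendieck-Witt Theory and Moduli Spaces of Odd Dimensional Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 3$ we identify the group completed moduli space of $(n-1)$-connected, $n$-parallelizable $(2n+1)$-manifolds with a pullback of a Madsen-Tillmann space over the Grothendieck-Witt theory of the integers. We deduce its rational cohomology, and the stable rational cohomology of the diffeomorphism groups of $\#^g(S^n\times S^{n+1})$, in all degrees.
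\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{History and Motivation}
Ever since Madsen and Weiss settled the Mumford conjecture \cite{MW}, cobordism categories have been the main source of information on the stable homology of diffeomorphism groups. For $d=2n$ or $2n+1$ let
\[\cM_d=\coprod_M \BDiff_\partial(M),\]
where $M$ ranges over the compact $(n-1)$-connected $d$-manifolds with boundary $S^{d-1}$ that are \emph{$n$-parallelizable}, meaning that the tangent bundle is trivial over an $n$-skeleton. This is a monoid under boundary connected sum. It comes with a scanning map
\[\Omega B\cM_d\longrightarrow \Omega^\infty\MT\theta^n_d,\]
where $\MT\theta^n_d$ is the Thom spectrum of the negative of the universal bundle over the $n$-connected cover $BO(d)\langle n\rangle$. Three facts about this map form our starting point.
\begin{enumerate}
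\item[i)] For even $d\geq 6$ it is an equivalence, by Galatius and Randal-Williams \cite{GRW1}.
\item[ii)] For odd $d$ it is not. Ebert \cite{E} showed that the tautological classes $\kappa_{\cL_i}$ of the Hirzebruch polynomials vanish on all oriented bundles of closed odd dimensional manifolds.
\item[iii)] For $n\geq4$, $n\neq 7$, the space $\Omega B\cM_{2n+1}$ is nevertheless an infinite loop space. This is the main theorem of Hebestreit and Perlmutter \cite{HP}.
\end{enumerate}
The homotopy type of this infinite loop space is left open in \cite{HP}. The purpose of the present paper is to determine it.

Put $\Lambda_n=\pi_nSO(n+1)$ and let $\bar\Lambda_n\subseteq\Z$ be the image of the Euler number. A $\bar\Lambda_n$-form over $\Z$ is an alternating form if $n$ is even, a symmetric form if $n=3,7$, and an even symmetric form otherwise. Let $\GW^{[1]}(\bar\Lambda_n)$ be the Grothendieck-Witt space of one-dimensional Poincar\'e complexes of this kind. Let $\Link$ be the monoid of those complexes whose homology is finite; these are finite abelian groups with a refined linking form. Precise definitions are in Section \ref{sec:alg}.

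\begin{mthm}
For every $n\geq3$ the scanning map is part of a homotopy cartesian square
\[\xymatrix{\Omega B\cM_{2n+1}\ar[r]\ar[d]&\Omega^\infty\MT\theta^n_{2n+1}\ar[d]\\
\cK(\Z)\times\Link^\grp\ar[r]&\GW^{[1]}(\bar\Lambda_n),}\]
whose lower map is the sum of the hyperbolic map on the $K$-theory space of $\Z$ and the canonical map on the group completion of $\Link$. Moreover, $\Omega B\cM_{2n+1}$ is an infinite loop space for every $n\geq 3$, including $n=3$ and $n=7$.
\end{mthm}

\subsection{The odd dimensional case}
Work in odd dimensions has taken two further directions. If part of the boundary is allowed to move, the stable homology is again accessible by Pontryagin-Thom theory. This was shown for handlebodies by Botvinnik and Perlmutter \cite{BP} and for more general triads by Lobo Fernandes \cite{F}.

With the whole boundary fixed, the closest result known to us is due to Ebert and Reinhold \cite{ER}. Let $U_{g,1}$ be $\#^g(S^n\times S^{n+1})$ with an open disc removed. Using surgery and pseudoisotopy theory they compute $H^*(\BDiff_\partial(U_{g,1});\Q)$ for large $g$ in degrees $*\leq n-3$. They remark that no convincing conjecture was available in general. They also record a suggestion of Hebestreit and Krannich that stabilizing by $U_{1,1}$ alone might give the same rational homology as stabilizing by all of $\cM_{2n+1}$.

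\subsection{Statement of results}
From now on $n\geq 3$, $\theta=\theta^n_{2n+1}$, $\cM=\cM_{2n+1}$, and $\Lambda$ denotes either $\Lambda_n$ or $\bar\Lambda_n$. The $\Lambda_n$-forms are those by which Wall classifies $(2n+2)$-dimensional handlebodies \cite{W1}. We attach to $\Lambda$ a submonoid $\cU=\cU_\Lambda\subseteq\cM$. For $\bar\Lambda_n$ it consists of the manifolds with torsion-free homology, and for $\Lambda_n$ of the connected summands of the manifolds $U_{g,1}$.

We construct a functor $\Phi\colon\cC\to\cA$ from a category of highly connected cobordisms to its counterpart for Poincar\'e complexes. The endomorphisms of the unit of $\cC$ form the monoid $\cM$, and $\cA$ contains corresponding monoids $\cU^\alg\subseteq\cM^\alg$. Everything else follows from the next result.

\begin{thmA}
Both squares in the following diagram are homotopy cartesian:
\[\xymatrix{B\cU\ar[r]\ar[d]&B\cM\ar[r]\ar[d]&B\cC\ar[d]^{B\Phi}\\
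B\cU^\alg\ar[r]&B\cM^\alg\ar[r]&B\cA.}\]
\end{thmA}

Let $\GW(\Lambda)$ be the group completion of the groupoid of unimodular $\Lambda$-forms. The outer rectangle yields an odd dimensional form of the Madsen-Weiss theorem.

\begin{corB}
The scanning map is part of a fibre sequence
\[\GW(\Lambda)\longrightarrow\Omega B\cU_\Lambda\longrightarrow\Omega^\infty\MT\theta,\]
and $\colim_g\BDiff_\partial(U_{g,1})\to\Omega_0B\cU_{\Lambda_n}$ is an integral homology equivalence.
\end{corB}

The ring $H^*(\Omega_0^\infty\MT\theta;\Q)$ is the exterior algebra on classes $\kappa_c$ of degree $|c|-2n-1$. Here $c$ runs through the monomials of degree greater than $2n+1$ in the Pontryagin classes $p_j$ with $\frac{n+1}4\leq j\leq n$.

\begin{corC}
The map $H^*(\Omega^\infty_0\MT\theta;\Q)\to H^*(\Omega_0B\cM_{2n+1};\Q)$ is surjective. Its kernel is the ideal generated by the classes $\kappa_{\cL_i}$.
\end{corC}

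\begin{corD}
The map $H^*(\Omega^\infty_0\MT\theta;\Q)\to \lim_gH^*(\BDiff_\partial(U_{g,1});\Q)$ is surjective. Its kernel is the ideal generated by the classes $\kappa_{\cL_i}$ and by the classes of degree one.
\end{corD}

Corollary C answers, with rational coefficients, the question of \cite{HP} whether there are stable classes beyond the tautological ones. Corollary D removes the bound $*\leq n-3$ from \cite[Theorem A]{ER}. For $n\geq4$ it describes $H^*(\BDiff_\partial(U_{g,1});\Q)$ in all degrees $*\leq\frac{g-4}2$, by Perlmutter's stability theorem in the form quoted in \cite[Section 1.2]{ER}. Comparing the two corollaries, the suggestion of Hebestreit and Krannich is correct for $n\not\equiv3\pmod 4$. For $n\equiv 3\pmod 4$ the two rings differ by one generator of degree one.

\subsection{Remarks}
Hebestreit and Perlmutter already propose to compare manifolds with Poincar\'e complexes, and to study the category of objects over $0$ \cite[Section 1.5]{HP}. We also take from them the observation that a Lagrangian makes spaces of middle dimensional surgery data contractible. The algebraic framework is that of \cite{C1,C2,C3} and of Hebestreit and Steimle \cite{HS}, which builds on Ranicki's algebraic surgery \cite{R}. Our resolutions by embedded handles are modelled on \cite{GRW2,GRW3}. Dividing a cobordism category by its closed manifolds is in the spirit of Steinebrunner's reduction sequence \cite{S}. The new point is Theorem \ref{thm:compare}: after dividing by $\cU$, the homology of a moduli space of nullbordisms is purely algebraic.

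We identify $\Omega B\cM$ as a space, and make no claim about the particular delooping constructed in \cite{HP}. The cases $n\leq 2$ are not covered, since we use the Whitney trick in dimension $2n$.

\subsection{Organization of the paper}
Sections \ref{sec:alg} and \ref{sec:geo} introduce $\cA$, $\cC$ and $\Phi$. In Section \ref{sec:comp} we state three technical theorems and deduce the results above from them. They are proved in Sections \ref{sec:algsplit} to \ref{sec:heegaard}, up to the contractibility of certain spaces of surgery data, which is the subject of Section \ref{sec:contr}.

We use the language of $\infty$-categories, so all fibres, limits, colimits and orbits $X\hq\cU$ are meant in the homotopical sense. Complexes are graded homologically, and free modules are finitely generated.

\section{Preliminaries on Forms and Algebraic Cobordisms}\label{sec:alg}

\subsection{Wall's forms}
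Let $e\colon\Lambda\to\Z$ be the Euler number, $\tau\in\Lambda$ the class of $TS^{n+1}$, and $A=\ker(e)$. Thus $A=0$ for $\Lambda=\bar\Lambda_n$. A \emph{$\Lambda$-form} on a free module $P$ is a $(-1)^{n+1}$-symmetric bilinear form $\lambda$ with a function $\alpha\colon P\to\Lambda$ such that
\[\alpha(x+y)=\alpha(x)+\alpha(y)+\lambda(x,y)\tau\qquad\text{and}\qquad e\alpha(x)=\lambda(x,x).\]
These form an abelian group $\Form_\Lambda(P)$.

Quadratic functors on the perfect derived category $\mathcal D^p(\Z)$, and maps between them, extend uniquely from free modules \cite[Section 4.2]{C1}. So there is a Poincar\'e structure $\QF$ with $\QF(P)=\Form_\Lambda(P)$ for free $P$, and with bilinear part $\BF(x,y)=\hom(x\otimes y,\Z)$. We write $\QF^{[k]}=\Sigma^k\QF$, and similarly for $\BF$. By \cite[Section 1.1]{C1}, a cofibre sequence $J\to x\to x'$ gives a fibre sequence
\begin{equation}\label{eq:tot}
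\QF(x')\longrightarrow\QF(x)\longrightarrow\QF(J)\times_{\BF(J,J)}\BF(J,x).
\end{equation}
For $x=0$ this amounts to a fibre sequence
\begin{equation}\label{eq:susp}
\Sigma\QF(J[1])\longrightarrow\QF(J)\longrightarrow\BF(J,J).
\end{equation}

\begin{Observation}\label{obs}
For free modules $P$ and $P'$ we read off the following.
\begin{enumerate}
\item[(a)] The spaces $\Omega^\infty\QF^{[1]}(P)$ and $\Omega^\infty\BF^{[1]}(P,P')$ are connected.
\item[(b)] The space $\Omega^\infty\QF^{[1]}(P[1])$ is the discrete group $\Hom(P,A)$.
\item[(c)] The group $\pi_0\QF^{[2]}(P[1])$ is the cokernel of $\Form_\Lambda(P)\to\Hom(P\otimes P,\Z)$. This is the group of $(-1)^n$-symmetric forms on $P$ with a quadratic refinement valued in $\Z/\mathrm{im}(e)$.
\end{enumerate}
A unimodular form as in (c) that has a Lagrangian is hyperbolic on it. A stably hyperbolic one is hyperbolic, by the classification in terms of rank, signature and Arf invariant.
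\end{Observation}

\subsection{The algebraic cobordism category}
The category $\Cob(\QF^{[1]})$ of \cite[Section 2.3]{C2} has as objects the Poincar\'e objects for $\QF^{[2]}$. Its morphisms are the Poincar\'e cobordisms $X\leftarrow w\to X'$. It is symmetric monoidal under orthogonal sum, and every morphism $c$ has a reverse $\bar c$. By definition $\GW^{[1]}(\Lambda)=\Omega B\Cob(\QF^{[1]})$.

\begin{defn}
Consider the subcategory of $\Cob(\QF^{[1]})$ with objects of the form $P[1]$, for $P$ free, and with those morphisms for which $w$ is a complex of free modules in degrees $0$ and $1$. Let $\cA$ be the component of $0$ in this subcategory, and put $\cM^\alg=\cA(0,0)$. Let $\Link\subseteq\cM^\alg$ consist of the complexes with finite homology.
\end{defn}

We need three facts. First,
\begin{equation}\label{eq:HS}
\Omega B\cA\simeq\GW^{[1]}(\Lambda).
\end{equation}
This is the case $d=1$, $m=0$, $p=1$ of the surgery theorem \cite[Theorem C]{HS}; its connectivity hypothesis holds because $\QF$ is connective on free modules. Second, the Grothendieck-Witt space of $\QF$ is the group completion $\GW(\Lambda)$ of the introduction \cite[Theorem B]{HS}. Third, by the Main Theorem of \cite{C2} there is a fibre sequence
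\begin{equation}\label{eq:Bott}
\GW(\Lambda)\xrightarrow{\ \mathrm{fgt}\ }\cK(\Z)\xrightarrow{\ \hyp\ }\GW^{[1]}(\Lambda).
\end{equation}

A \emph{surgery datum} on a Poincar\'e object $(X,q)$ is a map $J\to X$ with a nullhomotopy of the restriction of $q$. Sending a cobordism $X\leftarrow w\to X'$ to $J=\fib(w\to X')$ identifies the space of cobordisms starting at $X$ with the space of surgery data \cite[Proposition 2.4.3]{C2}. One recovers $w$ as the fibre of the map from $X$ to the dual of $J$, and $X'$ as $w/J$. A nullbordism $x\to X$ is its own surgery datum. We use the following version of this equivalence.

\begin{lemma}\label{lem:fact}
Let $c\colon X\to X'$ be a cobordism with surgery datum $J$. The space of factorizations $x\simeq x'\circ c$ of a nullbordism $x$ is, naturally in $c$, the space of maps of surgery data $J\to x$. The complex $x'$ is the cofibre of such a map.
\end{lemma}

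\begin{proof}
Pulling back along $w\to X'$ identifies complexes $x'$ over $X'$ with factorizations $J\to x\to w$ of $J\to w$. Such a factorization is the same as a factorization $J\to x\to X$, with a nullhomotopy of the image of $q|_x$ in $\BF^{[2]}(J,x)$ that extends the given one in $\BF^{[2]}(J,J)$.

By \eqref{eq:tot}, a nullhomotopy of the form on $x'$ is a nullhomotopy of $q|_x$ inducing the chosen ones in $\QF^{[2]}(J)$ and $\BF^{[2]}(J,x)$. The choice in $\BF^{[2]}(J,x)$ therefore cancels. So surgery data on $X'$ correspond to surgery data on $X$ under $J$. Corresponding data have the same result of surgery, so one is a nullbordism exactly if the other is.
\end{proof}

\subsection{Split nullbordisms}
Let $X=P[1]$ and $x\in\cA(X,0)$. The fibre $x^\circ$ of $x\to X$ is equivalent to $\hom(x,\Z)[1]$ and carries a $\QF^{[1]}$-form. By Observation \ref{obs}(b), restricting this form gives a homomorphism
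\[\beta_x\colon H_1(x^\circ)=\ker(H_1(x)\to P)\longrightarrow A.\]

\begin{defn}
We call $x$ a \emph{handlebody} if $H_0(x)=0$. We call it \emph{split} if $H_0(x)$ is torsion-free and $\beta_x=0$. The split elements of $\cM^\alg$ form the monoid $\cU^\alg$.
\end{defn}

A handlebody $v$ is a Lagrangian $L\subseteq P$ together with a nullhomotopy of the form on $L[1]$. By Observation \ref{obs}(b), handlebodies form a discrete space. Those with a given $L$ form a torsor under $\Hom(L,A)$, and the difference of $v$ and $v'$ is, up to sign, $\beta_{v'\circ\bar v}$.

Let $x$ be split, and let $L$ be the image of $H_1(x)\to P$. Then $L$ is the kernel of $P\to H_0(x^\circ)=\Hom(H_1(x),\Z)$, so $L=L^\perp$. Restricting the nullhomotopy along a section of $H_1(x)\to L$ gives a handlebody $v$. Changing the section by $f\colon L\to H_1(x^\circ)$ changes $v$ by $\beta_xf=0$. We call $v$ the \emph{type} of $x$, and write $\cA(X,0)_v$ for the space of split nullbordisms of type $v$.

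\begin{lemma}\label{lem:split}
Let $x\in\cA(X,0)$.
\begin{enumerate}
\item[(i)] For $h\in\cU^\alg$, the composite $h\circ x$ is split if and only if $x$ is, and then they have the same type.
\item[(ii)] If $x$ is split of type $v$, the fibre over $x$ of $v^*\colon\cU^\alg\to\cA(X,0)_v$ is the set of sections of $H_1(x)\to L$.
\item[(iii)] Let $c\colon X\to X'$ be a morphism of $\cA$ whose surgery datum $J$ is a free module. Then every homomorphism $J\to H_0(x)$ comes from a factorization $x\simeq x'\circ c$ in $\cA$. If the homomorphism is onto, $x'$ is a handlebody.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $h\circ x$ is the orthogonal sum of $h$ and $x$. Part (ii) follows from Lemma \ref{lem:fact}, as the relevant spaces of maps and nullhomotopies are discrete.

For (iii), realize the homomorphism by a map $J\to x$. It can be made a map over $X$ since $\Map(J,X)$ is connected, and then a map of surgery data by Observation \ref{obs}(a). Its cofibre has cells in degrees $0$ and $1$, and Lemma \ref{lem:fact} applies.
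\end{proof}

\section{Cobordism Categories of Highly Connected Manifolds}\label{sec:geo}

\subsection{The geometric category}
Consider the category whose objects are compact $2n$-manifolds $W\subset I^{2n}\times\R^\infty$ that agree with $D=I^{2n}\times\{0\}$ near $\partial I^{2n}\times\R^\infty$. Its morphisms are embedded cobordisms that are trivial there. We require objects and morphisms to be $(n-1)$-connected and $n$-parallelizable.

\begin{defn}
Let $\cC$ be the component of $D$ in this category.
\end{defn}

Thus $\cC(D,D)=\cM$. Juxtaposition of cubes makes $\cC$ monoidal with unit $D$, and bent cylinders show that every object has a dual. We write $\bar Y$ for the reverse of a cobordism $Y$, and $u\in\cM$ for $U_{1,1}$.

On the manifolds in question, $\theta$-structures relative to the standard part form a contractible space. Closing up with a disc therefore identifies $\cC$ with a component of the category $\Cob_\theta^{n-1}$ of \cite[Section 3.1]{HP}. By \cite[Theorems 3.1 and 4.1]{GRW1} and \cite{GMTW}, as recalled in \cite[Section 3.3]{HP}, we obtain equivalences
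\begin{equation}\label{eq:GRW}
\Omega B\cC\simeq\Omega B\Cob_\theta\simeq\Omega^\infty\MT\theta,
\end{equation}
under which $\Omega B\cM\to\Omega B\cC$ is the scanning map.

\begin{lemma}\label{lem:objects}
Every object of $\cC$ is diffeomorphic, relative to its boundary, to some $W_{g,1}=D\,\#\,\#^g(S^n\times S^n)$.
\end{lemma}

\begin{proof}
Since cobordisms can be reversed, there is a morphism $Y\colon W\to D$. Remove from $Y$ trivially attached $n$-handles whose cores generate $H_n(Y,W)$. What remains is a boundary connected sum of copies of $S^n\times D^{n+1}$, and it is a nullbordism of some $W\natural W_{k,1}$. So the quadratic intersection form of $W$ is stably hyperbolic, hence hyperbolic. By \cite{W1}, $W\cong W_{g,1}\#\Sigma$ for a homotopy sphere $\Sigma$. This sphere is $\theta$-nullbordant, and so it is standard by the proof of \cite[Proposition 3.2.1]{HP}.
\end{proof}

For any compact $2n$-manifold $N$ with boundary $\partial I^{2n}$, let $\cN(N)$ be the moduli space of all cobordisms from $N$ to $D$. The isotopy extension theorem has the following consequence, which we use without further mention. If $H\colon N\leadsto N'$ is the trace of some surgeries, then the fibre of $H^*\colon\cN(N')\to\cN(N)$ over $Z$ is the space of embeddings of the handles of $H$ into $Z$ that extend their attaching maps.

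\subsection{Forms from bordism classes}
We obtain quadratic refinements from fundamental classes in bordism, following an idea of Browder, Brown and Weiss; see \cite{We}. Put $m=n+1$ and let $\sM$ be the Thom spectrum of $BO\langle n\rangle$.

The Tate diagonal makes $\Z^{tC_2}$ a $\Z$-module. So the composite $\sM\to\Z\to\Z^{hC_2}\to\Z^{tC_2}$ extends to a $\Z$-linear map $\Z\otimes\sM\to\Z^{tC_2}$. By \cite[Section 3.2]{C1} this defines a Poincar\'e structure
\[\QF_\sM(x)=\hom(x\otimes x,\Z)^{hC_2}\times_{\hom(x,\Z^{tC_2})}\hom(x,\Z\otimes\sM).\]
By construction there is a map $\sM\to\QF_\sM(\Z)$. Assembly extends it to a natural map
\begin{equation}\label{eq:assembly}
\sM\wedge Z\longrightarrow\QF_\sM(\widetilde C^*(Z))
\end{equation}
on finite pointed complexes $Z$. The underlying bilinear form of the image of a class is the cup product evaluated on that class.

Let $\bar\QF_\sM$ be defined like $\QF_\sM$, with $\tau_{\geq1}(\Z\otimes\sM)$ in place of $\Z\otimes\sM$. The cofibre of $\bar\QF_\sM(x)\to\QF_\sM(x)$ is $\hom(x,\Z)$. If $x$ has cells in degrees $\geq -m$ only, this map is therefore an equivalence after applying $\Omega^{\infty+2n}$. Finally put
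\[\QF'(x)=\Sigma^{-2m}\bar\QF_\sM(x[-m]).\]

A compact $2m$-manifold $V$ with a normal $BO\langle n\rangle$-structure has a fundamental class $[V]\in\sM_{2m}(V,\partial V)$. For $z\in H_m(V)\cong H^m(V,\partial V)$ we obtain from \eqref{eq:assembly} an element $z^*[V]\in\pi_0\QF'(\Z)$.

\begin{lemma}\label{lem:wall}
For free $P$, the spectrum $\QF'(P)$ is connective and $\pi_0\QF'(P)\cong\Form_{\Lambda_n}(P)$, naturally in $P$. If $z\in H_m(V)$ is represented by an embedded sphere, then $z^*[V]\in\Lambda_n$ is its normal bundle.
\end{lemma}

\begin{proof}
There is a fibre sequence
\[\hom(P\otimes P,\Z)_{hC_2}\longrightarrow\QF'(P)\longrightarrow\hom(P,\tau_{\geq1}(\Z\otimes\sM))[-m],\]
with the action twisted by $(-1)^m$. As $H_i(\sM)=0$ for $0<i<m$, connectivity follows. Put $\Lambda'=\pi_0\QF'(\Z)$. The bilinear part provides $e'\colon\Lambda'\to\Z$ and $\tau'\in\Lambda'$, and we have an exact sequence
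\[H_{m+1}(\sM)\xrightarrow{\ \delta\ }\Z/(1-(-1)^m)\xrightarrow{\ \tau'\ }\Lambda'\longrightarrow H_m(\sM)\longrightarrow0.\]
Send $q\in\pi_0\QF'(P)$ to its bilinear form and the function $z\mapsto z^*q$. This identifies $\pi_0\QF'(P)$ with $\Form_{\Lambda'}(P)$, because it is an isomorphism for $P=\Z$ and on cross effects.

The function $z\mapsto z^*[V]$ refines the intersection form and is natural for embeddings of codimension zero. On an embedded sphere it is thus a function $\varphi(\xi)$ of the normal bundle $\xi$. Normal bundles obey the same addition formula \cite{W1}. Applying both formulas to plumbings of two disc bundles shows that $\varphi\colon\Lambda_n\to\Lambda'$ is additive, with $\varphi(\tau)=\tau'$ and $e'\varphi=e$.

The image of $\varphi(\xi)$ in $H_m(\sM)\cong\pi_mBO$ is obtained by capping the fundamental class of the disc bundle with the Thom class. Up to sign it is the stable class of $\xi$. Now $\Lambda_n\to\pi_mBO$ is onto with kernel generated by $\tau$. Hence $\varphi$ is onto, and its kernel consists of multiples of $\tau$.

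For even $m$ the kernel vanishes since $e'\tau'=2$. For $m=7$ we have $\tau=0$. For the other odd $m$ we have $2\tau=0$, and it remains to show that $\delta=0$. By construction $\delta$ factors through the map $H_{m+1}(\sM)\to H_{m+1}(H\Z)$ induced by the Thom class. The Hurewicz map of $BO\langle n\rangle$ is onto in degree $m+1$, so every class in $H_{m+1}(\sM)$ comes from a Thom spectrum $S^0\cup e^{m+1}$. Since $m+1\neq1,2,4,8$, Adams' Hopf invariant theorem shows that all Steenrod operations of positive degree vanish there. So the image of the class in $H_{m+1}(H\Z)$ is zero modulo $2$, and $\delta$ annihilates it.
\end{proof}

Truncation on free modules now gives a map $\QF'\to\QF$, for either choice of $\Lambda$. It is an equivalence on bilinear parts.

Let $Y$ be a compact oriented $(n-1)$-connected $n$-parallelizable $(2n+1)$-manifold. By the theorems of Hurewicz and Whitney, every class in $H_{n+1}(Y)$ is represented by an embedded sphere in $Y\times I$. The intersection form of $Y\times I$ vanishes. So by the lemma, normal bundles define a homomorphism
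\[\beta_Y\colon H_{n+1}(Y)\longrightarrow A,\]
which depends only on $Y\times I$.

\begin{defn}
Let $\cU=\cU_\Lambda\subseteq\cM$ consist of the $M$ with torsion-free homology and $\beta_M=0$.
\end{defn}

\begin{lemma}\label{lem:cofinal}
The monoid $\cU_{\Lambda_n}$ consists of the connected summands of the manifolds $U_{g,1}$.
\end{lemma}

\begin{proof}
Summands of $U_{g,1}$ satisfy both conditions. Conversely, let $M\in\cU_{\Lambda_n}$ with $H_n(M)$ of rank $g$. By the Whitney trick, bases of $H_n(M)$ and $H_{n+1}(M)$ are represented by disjoint spheres in $M\times I$, all with trivial normal bundle. By the $h$-cobordism theorem, $M\times I$ is a boundary connected sum of $g$ copies each of $S^n\times D^{n+2}$ and $S^{n+1}\times D^{n+1}$. Taking boundaries gives $\bar M\circ M\cong U_{2g,1}$.
\end{proof}

\subsection{The functor to Poincar\'e complexes}

\begin{Construction}\label{con:Phi}
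A $p$-simplex in the nerve of $\cC$ is a manifold $Y\subset I^{2n}\times\R\times\R^\infty$ with walls $a_0\leq\dots\leq a_p$, near which it is cylindrical. Let $Y_{ij}$ be the part over $[a_i,a_j]$, and let $Y_{ij}^+$ be its quotient by the part over $\partial I^{2n}$. The reduced cohomology of $Y^+_{ij}$ consists of $H^n(Y_{ij})$, $H^{n+1}(Y_{ij})$, and a copy of $\Z$ in degree $2n$ that is constant in $i$ and $j$. Put
\[\Phi(Y_{ij})=\tau_{\geq0}\big(\widetilde C^*(Y^+_{ij})[n+1]\big).\]
This complex has $H_1=H^n(Y_{ij})$ and $H_0=H^{n+1}(Y_{ij})$.

The normal bundle of $Y$ has a $BO\langle n\rangle$-structure, unique up to contractible choice. The Pontryagin-Thom collapse gives maps $[a_i,a_j]\to\Omega^{\infty+2n}(\sM\wedge Y_{ij}^+)$, compatible with inclusions of intervals. As intervals are contractible, this is a point of $\lim_{i\leq j}\Omega^{\infty+2n}(\sM\wedge Y^+_{ij})$. Apply \eqref{eq:assembly}, restrict to the truncation, and apply $\QF'\to\QF$. The result is a point of
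\[\lim_{i\leq j}\Omega^\infty\QF^{[2]}(\Phi(Y_{ij})).\]
By Mayer-Vietoris and Poincar\'e-Lefschetz duality, this is a $p$-simplex in the nerve of $\cA$. The construction is natural in $[p]$, so it defines a functor $\Phi\colon\cC\to\cA$.

When cubes are juxtaposed, the collapse map $(Y\natural Y')^+\to Y^+\vee Y'^+$ takes the Pontryagin-Thom class to the sum of the two classes, and it induces an equivalence on truncated cochains. These collapse maps are associative, so $\Phi$ is monoidal. Reversing a cobordism reverses its Pontryagin-Thom path, so $\Phi$ preserves reverses.
\end{Construction}

For $Y\in\cC(W,D)$ and $x=\Phi(Y)$, duality gives
\[H_0(x)=H_n(Y,W),\qquad H_1(x)=H_{n+1}(Y,W),\qquad H_1(x^\circ)=H_{n+1}(Y).\]
The form on $x^\circ$ comes from $[Y]\in\sM_{2n+1}(Y,\partial Y)$, whose suspension is $[Y\times I]$. The map \eqref{eq:assembly} commutes with suspension, which for $\QF$ is the first map in \eqref{eq:susp}. Hence $\beta_x=\pm\beta_Y$, and in particular $\cU=\Phi^{-1}(\cU^\alg)$. We call $Y$ split of type $v$ if $\Phi(Y)$ is, and write $\cC(W,D)_v$ for the space of such $Y$.

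For an embedding $b$ of copies of $S^n\times D^n$ into $W$, let $T_b\colon W\leadsto W^b$ be the trace of surgery on $b$. If the cores represent a basis of a Lagrangian, then $T_b$ is a morphism of $\cC$, and $W^b\cong D$ by Lemma \ref{lem:objects}.

\begin{proposition}\label{prop:full}
Let $v$ be a handlebody on $\Phi(W)$, and fix a basis of its Lagrangian $L$. Then $v\simeq\Phi(T_b)$ for some $b$ whose cores represent this basis. Moreover, $\Phi$ is essentially surjective, and surjective on components of morphism spaces.
\end{proposition}

\begin{proof}
There are two quadratic refinements of the intersection form on $H_n(W)$. One is given by $\Phi(W)$. The other is given by normal bundles of embedded spheres, with values in $\ker(\pi_{n-1}SO(n)\to\pi_{n-1}SO)=\Z/\mathrm{im}(e)$. Both vanish on the standard basis of $H_n(W_{g,1})$, since each basis element lies in the Lagrangian of a geometric handlebody. So they agree, and $\Phi(W)$ is hyperbolic.

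The basis of $L$ is therefore represented by disjoint spheres with trivial normal bundles, which gives an embedding $b$. Change the framings by elements $\gamma_i\in\pi_nSO(n)$ to obtain $b'$. Then $T_{b'}\circ\bar T_b$ contains $(n+1)$-spheres with normal bundles $\gamma_i$. So $\Phi(T_{b'})$ and $\Phi(T_b)$ differ by the images of the $\gamma_i$ in $A$. As $\pi_nSO(n)\to A$ is onto, the first claim follows.

Let $x\in\cA(X,0)$. Attaching $k$ trivial $n$-handles gives a morphism $X\to X\oplus\Phi(W_{k,1})$ with surgery datum $\Z^k$. By Lemma \ref{lem:split}(iii), for large $k$ the nullbordism $x$ is the composite of this morphism with a handlebody. So $X$ is stably hyperbolic, hence hyperbolic, hence of the form $\Phi(W)$. By the first claim, $x$ is then in the image of $\Phi$. Morphisms with arbitrary target reduce to this case, since $\Phi$ is monoidal and objects of $\cC$ have duals.
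\end{proof}

\section{Comparison of the Two Cobordism Categories}\label{sec:comp}

\subsection{The technical theorems}
The first theorem is purely algebraic and is proved in Section \ref{sec:algsplit}.

\begin{theorem}\label{thm:algmonoid}
The hyperbolic functor induces an equivalence $\cK(\Z)\to\Omega B\cU^\alg$. For $\Lambda=\bar\Lambda_n$ it induces, together with the inclusion of $\Link$, an equivalence $\cK(\Z)\times\Link^\grp\to\Omega B\cM^\alg$.
\end{theorem}

The second says that a split nullbordism carries no stable information beyond its type. Its two halves are proved in Sections \ref{sec:algsplit} and \ref{sec:geosplit}.

\begin{theorem}\label{thm:acyclic}
For every object $W$ of $\cC$ and every handlebody $v$ on $\Phi(W)$, the spaces $\cA(\Phi(W),0)_v\hq\cU^\alg$ and $\cC(W,D)_v\hq\cU$ are acyclic.
\end{theorem}

The third is deduced from the second in Section \ref{sec:heegaard}.

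\begin{theorem}\label{thm:compare}
For every object $W$ of $\cC$, the map $\cC(W,D)\hq\cU\to\cA(\Phi(W),0)\hq\cU^\alg$ is a homology equivalence.
\end{theorem}

\subsection{A criterion for cartesian squares}
The passage from morphism spaces to classifying spaces is formal, because objects have duals.

\begin{proposition}\label{prop:formal}
Let $\Phi\colon\cC\to\cA$ be any monoidal functor of small monoidal $\infty$-categories that is essentially surjective and surjective on components of morphism spaces. Suppose that every object of $\cA$ has a dual. Let $\cU\subseteq\cC(1,1)$ and $\cU'\subseteq\cA(1,1)$ be submonoids that are unions of components, with $\Phi(\cU)\subseteq\cU'$. If
\[\cC(W,1)\hq\cU\longrightarrow\cA(\Phi(W),1)\hq\cU'\]
is a homology equivalence for all $W$, then $B\cU\to B\cU'\times_{B\cA}B\cC$ is an equivalence.
\end{proposition}

\begin{proof}
Let $F(X)=\colim_{W\in\cC^{\mathrm{op}}}\cA(\Phi(W),X)$ be the classifying space of the category $\Phi/X$. If $X\simeq\Phi(W)$, every object of $\Phi/X$ maps to $(W,\mathrm{id})$. So all the spaces $F(X)$ are connected. The tensor product gives natural maps $F(X)\times F(X')\to F(X\otimes X')$, which are associative and unital up to homotopy.

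We claim that $F$ sends every morphism to an equivalence. Pick $a\in F(X)$ and define $t_X\colon F(1)\to F(X)$ by $y\mapsto ya$. By connectivity, $f_*t_X\simeq t_{X'}$ for every $f\colon X\to X'$. So it suffices to show that $t_X$ is an equivalence.

Choose duality maps $\varepsilon\colon X\otimes X^\vee\to1$ and $\eta\colon1\to X^\vee\otimes X$, and a point $b\in F(X^\vee)$. Define $s\colon F(X)\to F(1)$ by $s(x)=\varepsilon_*(xb)$. A path from $\varepsilon_*(ab)$ to the unit gives $st_X\simeq\mathrm{id}$. A path from $ba$ to $\eta_*(1)$ gives homotopies
\[t_Xs(x)\simeq(\varepsilon\otimes X)_*(x\,ba)\simeq(\varepsilon\otimes X)_*(X\otimes\eta)_*(x)\simeq x.\]
This proves the claim.

By Quillen's Theorem B, $F$ classifies the fibration $B\cC\to B\cA$. So the pullback in the statement is $F(1)\hq\cU'$. Since $\colim_W\cC(W,1)$ is contractible, the map $B\cU\to F(1)\hq\cU'$ is the colimit of the given homology equivalences, and hence a homology equivalence. Its source is a connected monoid. So is its target, being a pullback of monoids. Both are therefore simple spaces, and the map is an equivalence.
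\end{proof}

\subsection{Deduction of the main results}

\begin{proof}[Proof of Theorem A]
By Proposition \ref{prop:full} and Theorem \ref{thm:compare} we may apply Proposition \ref{prop:formal} to $\Phi$. So the outer rectangle is cartesian. We may also apply it to the full subcategories on the unit objects, so the left square is cartesian. The three vertical maps thus have the same fibre. As their targets are connected, the right square is cartesian as well.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Take $\Lambda=\bar\Lambda_n$, loop the right square of Theorem A, and insert \eqref{eq:HS}, \eqref{eq:GRW} and Theorem \ref{thm:algmonoid}. This gives the cartesian square.

For $n\neq3,7$ the last assertion is the theorem of \cite{HP}, so let $n=3$ or $7$. The lower map of the square is an infinite loop map. It suffices to show that the right one is too.

Here $\QF$ is the genuine symmetric structure, and it maps to the homotopy symmetric structure $\QF^s$. The map $L^{gs}_k(\Z)\to L^s_k(\Z)$ is an isomorphism for $k\geq-2$ \cite{C3}; for $k=-2,-1$ both sides vanish. By the fibre sequence $\mathrm K_{hC_2}\to\mathrm{GW}\to\mathrm L$ of \cite{C2}, we get $\GW^{[1]}(\Lambda)\simeq\Omega B\Cob(\QF^{s[1]})$.

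Symmetric forms require only an orientation. Applying Construction \ref{con:Phi} to unreduced cochains, without truncating, therefore gives a symmetric monoidal functor
\[\Psi\colon\Cob_\theta\longrightarrow\Cob(\QF^{s[1]}),\qquad Y\longmapsto C^*(Y)[n+1].\]
So $\Omega B\Psi$ is an infinite loop map.

Let $Y$ be a simplex of $\cC$, and let $\hat Y$ be its closure by a disc. The projection to $I^{2n}$ gives a map $\hat Y\to S^{2n}$, of degree one on each wall. Hence the constant diagram at $\Psi(S^{2n})$ is naturally an orthogonal summand of $\Psi(\hat Y)$. Its complement is connective, so it maps to $\tau_{\geq0}\Psi(\hat Y)=\Phi(Y)\oplus\Z[n+1]$, and the composite to $\Phi(Y)$ is an equivalence. For degree reasons, the form on this truncation is pulled back from $\Phi(Y)$. So the restriction of $\Psi$ to $\cC$ is the sum of $\Phi$ and a constant functor. This identifies the right map of the square with $\Omega B\Psi$.
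\end{proof}

\begin{proof}[Proof of Corollary B]
By Theorems A and \ref{thm:algmonoid}, the scanning map on $\Omega B\cU$ is a pullback of $\hyp\colon\cK(\Z)\to\GW^{[1]}(\Lambda)$. Now use \eqref{eq:Bott}. The second assertion follows from Lemma \ref{lem:cofinal} and the group completion theorem \cite{MS}.
\end{proof}

For the rational statements we need one computation.

\begin{lemma}\label{lem:borel}
For $k\geq1$, the group $\pi_k\GW(\Lambda)\otimes\Q$ is $\Q$ if $4$ divides $k+2n+2$, and zero otherwise.
\end{lemma}

\begin{proof}
The homology of a component of $\GW(\Lambda)$ is the colimit of the homology of the automorphism groups along a cofinal sequence of forms $(P,\lambda,\alpha)$. If $A$ is finite, these groups have finite index in the isometry groups of $\lambda$.

Otherwise $\Lambda=\Lambda_n$ and $n\equiv3\pmod4$. Then $\alpha$ is determined by $\lambda$ and by its stabilization $P\to\pi_nSO=\Z$, which is a linear form $\lambda(p,-)$. There is a unimodular form of rank two with $\lambda(p,p)\neq0$, so we may assume $\lambda(p,p)\neq0$ all along the sequence. The automorphism group is then arithmetic in the orthogonal group of $p^\perp$.

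In all cases we have arithmetic subgroups of symplectic groups (for even $n$) or orthogonal groups (for odd $n$), with Witt index tending to infinity. By Borel \cite{Bo}, their rational cohomology is polynomial in a range tending to infinity. There is one generator in each degree $4i-2$, respectively $4i$, for $i\geq 1$. These generators are characteristic classes of the flat bundle $(P\otimes\R,\lambda)$, so they are compatible with stabilization.
\end{proof}

\begin{proof}[Proof of Corollaries C and D]
For $k\geq 1$ put
\[V_k=\pi_k(\MT\theta)\otimes\Q=H_{k+2n+1}(BO(2n+1)\langle n\rangle;\Q).\]
This vanishes unless $k+2n+1=4i$. In that case the functional $\kappa_{\cL_i}\colon V_k\to\Q$ is non-zero. Indeed, $i$ is a sum of integers between $\frac{n+1}4$ and $n$, and every Pontryagin monomial of degree $4i$ has a non-zero coefficient in $\cL_i$ \cite{BB}.

Corollary B gives an exact sequence
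\[V_{k+1}\xrightarrow{\ \partial\ }\pi_k\GW(\Lambda)\otimes\Q\longrightarrow\pi_k(\Omega B\cU)\otimes\Q\longrightarrow V_k\xrightarrow{\ \partial\ }\pi_{k-1}\GW(\Lambda)\otimes\Q.\]
By Ebert's theorem, $\ker\partial\subseteq\ker\kappa_{\cL_i}$, so $\partial\neq0$ on $V_k$ whenever $k+2n+1=4i$. By Lemma \ref{lem:borel}, $\partial$ is therefore onto for all $k\geq2$. Hence $\pi_k(\Omega B\cU)\otimes\Q$ injects into $V_k$ for all $k\geq1$, with image $\ker\kappa_{\cL_i}$ for $k\geq2$. It remains to find the image for $k=1$ and odd $n$.

Let $\Lambda=\bar\Lambda_n$. Then $\pi_0\GW(\Lambda)\otimes\Q$ is detected by rank and signature. The rank factors through $\pi_0\Omega B\cU$, so it vanishes on the image of $\partial$. This image is thus one-dimensional, and again $\ker\partial=\ker\kappa_{\cL_i}$.

Let $\Lambda=\Lambda_n$. The dual of $V_1$ is spanned by $\kappa_{\cL_i}$ and, if $n+1=4j$, by $\kappa_{p_j^2}$. On a mapping torus of $\#^g(S^n\times S^{n+1})$, the class $p_j$ restricts to zero on the fibre. So it is pulled back from a suspension and has square zero. The image in $V_1$ is therefore trivial.

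The rational homology of a connected double loop space is the free graded commutative algebra on its rational homotopy. Corollary D follows, as does the statement of Corollary C for $\cU_{\bar\Lambda_n}$ in place of $\cM$.

Finally, Theorems A and \ref{thm:algmonoid} give a fibre sequence $\Omega B\cU_{\bar\Lambda_n}\to\Omega B\cM\to\Link^\grp$. A finite abelian group has finitely many automorphisms, and the value of $\QF$ on it has finite homotopy groups. So the components of $\Link$ are rationally acyclic, and by the group completion theorem so are those of $\Link^\grp$. This proves Corollary C.
\end{proof}

\section{Split Nullbordisms of Poincar\'e Complexes}\label{sec:algsplit}
Here we prove Theorem \ref{thm:algmonoid} and the algebraic half of Theorem \ref{thm:acyclic}. We also write $u$ for the element $\Phi(u)=\hyp(\Z)$ of $\cU^\alg$.

\subsection{Two homological tools}

\begin{lemma}\label{lem:loc}
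A map of $\cU$-spaces that induces an isomorphism on $H_*(-)[u^{-1}]$ induces a homology equivalence on orbits. The same holds for $\cU^\alg$.
\end{lemma}

\begin{proof}
Over a field $\Bbbk$, the bar spectral sequence for $Z\hq\cU$ starts from $\mathrm{Tor}^{H_*(\cU)}(\Bbbk,H_*(Z))$. The element $u$ is central and acts on $\Bbbk$ as the identity. So this term does not change when $u$ is inverted on $H_*(Z)$.
\end{proof}

The second tool is Betley's theorem \cite[Theorem 4.2]{Be}. If $\Theta$ is a polynomial functor from free $\Z$-modules to abelian groups with $\Theta(0)=0$, then
\begin{equation}\label{eq:betley}
\colim_k H_*(GL_k(\Z);\Theta(\Z^k))=0.
\end{equation}

\subsection{Proof of Theorem \ref{thm:algmonoid}}\label{sub:algmonoid}
Let $\cM_0^\alg\subseteq\cM^\alg$ consist of the $c$ with $\beta_c=0$. This is all of $\cM^\alg$ when $\Lambda=\bar\Lambda_n$. Regard such a $c$ as a Poincar\'e object for $\QF^{[1]}$, and put $F=H_1(c)$. By Observation \ref{obs}(b), the canonical map $F[1]\to c$ is a surgery datum in a unique way. The result $t$ of the surgery has as its homology the torsion of $H_0(c)$. With $\Proj$ the groupoid of free modules, we obtain a map
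\[\pi\colon\cM^\alg_0\longrightarrow\Proj\times\Link,\qquad c\longmapsto(F,t).\]
It has the section $(F,t)\mapsto\hyp(F^*)\oplus t$, and $\cU^\alg$ is the preimage of $\Proj\times\{0\}$.

The reverse of the trace has a surgery datum $F^*[-1]\to t$. Conversely, surgery on any such datum produces an element of $\cM^\alg_0$ with $H_1=F$. By the surgery equivalence, the fibre of $\pi$ over $(F,t)$ is thus the space $Z_t(F)$ of surgery data $F^*[-1]\to t$. This space is functorial for \emph{all} homomorphisms of free modules, and stabilization by $u$ is induced by $F\to F\oplus\Z$.

By its definition and by \eqref{eq:susp}, there are natural principal fibrations
\begin{gather*}
\Omega^\infty\QF(F^*[-1])\longrightarrow Z_t(F)\longrightarrow K(F\otimes H_0(t),1),\\
K(\Form_\Lambda(F^*),1)\longrightarrow\Omega^\infty\QF(F^*[-1])\longrightarrow K(F\otimes F,2).
\end{gather*}
Homology groups of Eilenberg-Mac Lane spaces are polynomial functors of the abelian group. Polynomial functors are closed under composition, subquotients and extensions. So $Z_t(F)$ is connected, and for $j>0$ the functor $F\mapsto H_j(Z_t(F))$ is polynomial and vanishes at $0$.

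By \eqref{eq:betley} and the Serre spectral sequence, the section of $\pi$ becomes a homology isomorphism after inverting $u$. This holds over each $t$, and hence also over $\Link$. Both claims now follow from the group completion theorem. \qed

\subsection{Proof of the algebraic half of Theorem \ref{thm:acyclic}}
Let $X=\Phi(W)$, and let $L$ be the Lagrangian of $v$. Let $v'\colon0\to X$ be the reverse of a handlebody whose Lagrangian is complementary to $L$. Then $v\circ v'\simeq0$. So precomposition with $v'$ is a retraction
\[r\colon\cA(X,0)_v\longrightarrow\cU^\alg\]
of $v^*$, and $H_1(r(x))=\ker(H_1(x)\to L)$.

By Lemma \ref{lem:split}(ii), $v^*$ is surjective on components. So the fibre of $r$ over $h$ is connected. Its loop space is the fibre of $v^*$, which is the set of splittings of $0\to H_1(h)\to H_1(x)\to L\to0$. The action on this extension therefore identifies the fibre of $r$ with $K(\Hom(L,H_1(h)),1)$.

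For $j>0$, the $j$-th homology of this fibre is $\bigwedge^j\Hom(L,F)$, where $F=H_1(h)$. Apply \eqref{eq:betley} to the functors $H_i(Z_0(F))\otimes\bigwedge^j\Hom(L,F)$. It shows that the homology of $\cU^\alg$ with coefficients in $\bigwedge^j\Hom(L,F)$ vanishes after inverting $u$. So $r$ is an isomorphism on $H_*(-)[u^{-1}]$. As $\cU^\alg\hq\cU^\alg$ is contractible, Lemma \ref{lem:loc} finishes the proof. \qed

\section{Split Nullbordisms of Manifolds}\label{sec:geosplit}
We turn to the geometric half of Theorem \ref{thm:acyclic}. We cut a split nullbordism along $(n+1)$-discs, and begin by analysing the manifolds that result.

\subsection{Surgery below the middle dimension}\label{sub:below}
Let $T\colon D\leadsto N$ be the trace of $k$ surgeries on $n$-spheres in $D$. Let $\cN_T\subseteq\cN(N)$ consist of the $(n-1)$-connected $Z$ with $Z\circ T\in\cU$.

\begin{proposition}\label{prop:below}
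If $\beta_T=0$, then $\cN_T\hq\cU$ is acyclic.
\end{proposition}

The belt spheres of $T$ give an embedding $s\colon\coprod_kS^{n-1}\times\R^{n+1}\to N$. Choose pairwise disjoint round balls $B_0,B_1,\dots\subset\R^{n+1}$, with $B_0$ the unit ball. Let $s_j$ be the restriction of $s$ to $\coprod_kS^{n-1}\times B_j$. Thus $\bar T$ is the trace of surgery on $s_0$.

For $Z\in\cN_T$ we define a semi-simplicial space $\mathbf E_\bullet(Z)$. A vertex is a label $j\geq1$ together with an embedding $\coprod_kD^n\times B_j\to Z$ that extends $s_j$. A $p$-simplex is a $(p+1)$-tuple of vertices with distinct labels and disjoint images.

\begin{proposition}\label{prop:E}
The space $|\mathbf E_\bullet(Z)|$ is weakly contractible.
\end{proposition}

This is proved in Section \ref{sec:contr}.

\begin{proof}[Proof of Proposition \ref{prop:below}]
The handlebody $T\times I$ has zero intersection form. By \cite{W1} it is a boundary connected sum of disc bundles over $S^{n+1}$, whose classes vanish in $\Lambda$ by assumption. So the double $\bar T\circ T$ is a connected sum of the corresponding sphere bundles, and lies in $\cU$. We thus have $\cU$-equivariant maps
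\[\cN_T\xrightarrow{\ T^*\ }\cU\xrightarrow{\ \bar T^*\ }\cN_T.\]
Their composite $\epsilon$ glues on the cobordism $K=T\circ\bar T$. On orbits, $\epsilon$ factors through a contractible space. By Lemma \ref{lem:loc} it suffices to show that $\epsilon$ is an isomorphism on $H_*(\cN_T)[u^{-1}]$.

Let $\mathbf E_p$ be the moduli space of manifolds $Z\in\cN_T$ together with a point of $\mathbf E_p(Z)$. Then $|\mathbf E_\bullet|\simeq\cN_T$ by Proposition \ref{prop:E}. The cobordism $K$ is obtained from $N\times I$ by surgery on $s_0\times\{\frac12\}$, and it is a product away from $s_0$. Extending handles across this product lifts $\epsilon$ to an equivariant self-map of $\mathbf E_\bullet$. It suffices to treat each $\mathbf E_p$.

Fix labels $j_0,\dots,j_p$, and let $N'$ be the result of surgery on $N$ along $s_{j_0},\dots,s_{j_p}$. Removing the handles identifies the part of $\mathbf E_p$ with these labels with a union of components of $\cN(N')$. There $\epsilon$ glues on the cobordism $K'$ obtained from $N'\times I$ by surgery on $s_0\times\{\frac12\}$.

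Since $s_0$ is parallel to $s_{j_0}$, its framed spheres bound disjoint framed discs in $N'$. So $K'$ is the connected sum of $N'\times I$ with $k$ copies of $S^n\times S^{n+1}$. As $N'$ is connected, $\epsilon$ is homotopic on $\mathbf E_p$ to multiplication by $u^k$.
\end{proof}

\subsection{Surgery in the middle dimension}
Fix $W$, a handlebody $v$ on $\Phi(W)$, and a basis $l_1,\dots,l_g$ of its Lagrangian $L\subseteq H_n(W)$. For $g=0$ there is nothing to prove, so let $g>0$.

\begin{defn}
Let $\mathbf S_0$ be the space of embeddings $b\colon\coprod_gS^n\times D^n\to\mathrm{int}(W)$ whose cores represent $l_1,\dots,l_g$ and for which $\Phi(T_b)\simeq v$. Let $\mathbf S_p\subseteq\mathbf S_0^{p+1}$ consist of the tuples with disjoint images.

For $Y\in\cC(W,D)_v$, let $\mathbf D_0(Y)$ be the space of embeddings of handles $\coprod_gD^{n+1}\times D^n\to Y$ whose attaching map lies in $\mathbf S_0$. Let $\mathbf D_p(Y)\subseteq\mathbf D_0(Y)^{p+1}$ consist of the tuples with disjoint images whose $g(p+1)$ cores form part of a basis of $H_{n+1}(Y,W)$.
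\end{defn}

Let $Y_\infty$ be the union of $Y\subset u\circ Y\subset u^2\circ Y\subset\cdots$. The next statement is also proved in Section \ref{sec:contr}.

\begin{proposition}\label{prop:SD}
The spaces $|\mathbf S_\bullet|$ and $|\mathbf D_\bullet(Y_\infty)|$ are weakly contractible.
\end{proposition}

\begin{proof}[Proof of the geometric half of Theorem \ref{thm:acyclic}]
Let $\mathbf D_p$ be the moduli space of manifolds $Y\in\cC(W,D)_v$ together with a point of $\mathbf D_p(Y)$. Forgetting the handles, or remembering only their attaching maps, gives
\[\cC(W,D)_v\hq\cU\longleftarrow|\mathbf D_\bullet|\hq\cU\longrightarrow|\mathbf S_\bullet|.\]
After forming mapping telescopes for $u$, the map $|\mathbf D_\bullet|\to\cC(W,D)_v$ has the contractible fibres $|\mathbf D_\bullet(Y_\infty)|$. By Lemma \ref{lem:loc}, the left map is a homology equivalence. Since $|\mathbf S_\bullet|$ is contractible, it suffices to show that $\mathbf D_p\hq\cU\to\mathbf S_p$ has acyclic fibres.

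Let $b=(b_0,\dots,b_p)\in\mathbf S_p$. Identify $W^{b_0}$ with $D$, and write $T_b=T\circ T_{b_0}$, where $T\colon D\leadsto W^b$ is the trace of the remaining surgeries. Removing the handles identifies the fibre of $\mathbf D_p$ over $b$ with a space of manifolds $Z\in\cN(W^b)$, where $Y=Z\circ T_b$.

The condition $Y\in\cC(W,D)_v$ says that $Z\circ T\in\cU$. The manifold $Y$ arises from $Z$ by attaching $n$-handles, and $H_n(Y)\to H_n(Y,Z)$ is given by intersecting with the chosen cores. So the condition on the cores says that this map is onto, that is, that $Z$ is $(n-1)$-connected. The fibre is therefore $\cN_T$. By Proposition \ref{prop:below} it remains to check that $\beta_T=0$.

The group $H_{n+1}(T)=H_{n+1}(T_b)$ is generated by the images of the groups $H_{n+1}(T_{(b_0,b_i)})$. Both $T_{(b_0,b_i)}\times I$ and $(T_{b_i}\circ\bar T_{b_0})\times I$ arise from $W\times I^2$ by attaching handles along $b_0$ and $b_i$, over two points of $\partial I^2$. Since $b_0$ and $b_i$ are disjoint, the choice of these points does not matter, and the two manifolds are diffeomorphic. On the second one, $\beta$ is the difference of $\Phi(T_{b_i})$ and $\Phi(T_{b_0})$. Both are $v$, so it vanishes.
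\end{proof}

\section{Reduction to Split Nullbordisms}\label{sec:heegaard}

\subsection{A semi-simplicial resolution}
Any nullbordism becomes a handlebody once enough $n$-handles are drilled out. We organize the ways of doing this.

Choose disjoint discs $D_1,D_2,\dots$ in the interior of $W$. In $D_j$ choose $j$ disjoint trivial embeddings of $S^{n-1}\times D^{n+1}$. For a finite set $S$ of labels, let $H_S\colon W\to W_S$ be the trace of surgery on the embeddings in the discs $D_j$ with $j\in S$. As the handles are disjoint, $S\mapsto H_S$ is a functor from the poset of finite sets of labels to $\cC_{W/}$. The surgery datum of $\Phi(H_S)$ is the free module $J_S=\bigoplus_{j\in S}J_j$, where $J_j=\Z^j$.

Call a nullbordism of $W_S$, or of $\Phi(W_S)$, \emph{admissible} if for every non-empty $S'\subseteq S$ the induced nullbordism of $W_{S'}$, or of $\Phi(W_{S'})$, is split. By Lemma \ref{lem:split}(i), for non-empty $S$ these are the split nullbordisms whose type lies in the set $\mathcal V_S$ of admissible handlebodies. Put
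\[\mathbf H_p=\coprod_{(j_0,\dots,j_p)}\ \coprod_{v\in\mathcal V_S}\cC(W_S,D)_v,\qquad
\mathbf H^\alg_p=\coprod_{(j_0,\dots,j_p)}\ \coprod_{v\in\mathcal V_S}\cA(\Phi(W_S),0)_v,\]
where the labels $j_i$ are distinct and $S=\{j_0,\dots,j_p\}$. These are semi-simplicial spaces with actions of $\cU$ and $\cU^\alg$, and $\Phi$ maps the first to the second.

\begin{proposition}\label{prop:H}
The augmentations $|\mathbf H_\bullet|\to\cC(W,D)$ and $|\mathbf H^\alg_\bullet|\to\cA(\Phi(W),0)$ are equivalences.
\end{proposition}

The proof is again in Section \ref{sec:contr}.

\subsection{Proof of Theorem \ref{thm:compare}}
By Theorem \ref{thm:acyclic}, the map $\mathbf H_p\hq\cU\to\mathbf H_p^\alg\hq\cU^\alg$ is a disjoint union of maps between acyclic spaces. So it is a homology equivalence. Orbits commute with geometric realization, and Proposition \ref{prop:H} gives the claim. \qed

\section{Contractibility of the Spaces of Surgery Data}\label{sec:contr}
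It remains to prove Propositions \ref{prop:E}, \ref{prop:SD} and \ref{prop:H}.

\subsection{A simplicial technique}
The following lemma adapts the discretization argument of \cite[Section 5]{GRW2}.

\begin{lemma}\label{lem:cone}
Consider a simplicial complex whose vertex set is a Hausdorff space $X_0$, and whose ordered $p$-simplices form an open subset $X_p\subseteq X_0^{p+1}$. Suppose certain finite sets of vertices are declared \emph{generic}. Assume that these include all simplices and the empty set, are closed under passage to subsets, and satisfy the following.
\begin{enumerate}
\item[(a)] Let $\Sigma$ be a finite set of vertices, $\Sigma_0\subseteq\Sigma$ generic and $x\in\Sigma$. Then there is a vertex $x'\notin\Sigma$ such that $\Sigma_0\cup\{x'\}$ is generic, and $\sigma\cup\{x'\}$ is a simplex for every simplex $\sigma\subseteq\Sigma$ containing $x$.
\item[(b)] Let $\Sigma$ be generic. Then there is a vertex $y\notin\Sigma$ such that $\sigma\cup\{y\}$ is a simplex for every, possibly empty, simplex $\sigma\subseteq\Sigma$.
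\end{enumerate}
Then $|X_\bullet|$ is weakly contractible.
\end{lemma}

\begin{proof}
For a possibly empty ordered simplex $\sigma$, let $\mathrm{Lk}(\sigma)$ be the discrete semi-simplicial set of those $\rho$ for which $(\sigma,\rho)$ is an ordered simplex. We first show that it is contractible. A map from a sphere into it involves only finitely many vertices. By (a) we may replace them one at a time, moving the barycentric weight of $x$ to $x'$ inside the simplices $(\dots,x,x',\dots)$. In the end they form a generic set together with $\sigma$. By (b), the map then extends over a cone.

Let $Z_{p,q}$ be the set $X_{p+q+1}$, topologized as an open subset of $X_p\times X_q^\delta$. The map $|Z_{p,\bullet}|\to X_p$ is a Serre microfibration with the contractible fibres $|\mathrm{Lk}(\sigma)|$. It is therefore a weak equivalence \cite[Sections 2.2 and 2.3]{GRW2}, and so is $|Z_{\bullet,\bullet}|\to|X_\bullet|$. By linear interpolation in the simplices $(\sigma,\rho)$, this map is homotopic to one that factors through $|X^\delta_\bullet|=|\mathrm{Lk}(\emptyset)|$, which is contractible.
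\end{proof}

If all finite sets are declared generic, then (b) implies (a). In the applications we replace the condition that embeddings have disjoint images by the condition that they have disjoint cores. Shrinking tubular neighbourhoods shows that this does not change the weak homotopy type in any simplicial degree.

\subsection{Handles below the middle dimension}
Here the cores have dimension $n$ in a $(2n+1)$-manifold. A new core can be made disjoint from finitely many others by general position, and we declare all finite sets generic.

\begin{proof}[Proof of Proposition \ref{prop:E}]
Given finitely many vertices, choose a new label $j$. Since $Z$ is $(n-1)$-connected, the cores of $s_j$ bound disjoint embedded $n$-discs that miss the given cores. Together with a cocore of $T$, each of these discs forms an $n$-sphere in $Z\circ T$. The normal bundle of this sphere is the obstruction to extending the framing over the disc. It is trivial because $Z\circ T$ is $n$-parallelizable. This verifies (b).
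\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:H}]
We begin with manifolds. The fibre of $\mathbf H_\bullet$ over $Y$ has as vertices a label $j$ together with an embedding of the handles of $H_{\{j\}}$ whose complement is split. A set of vertices is a simplex if they are disjoint, have distinct labels, and every non-empty subset has split complement.

Given finitely many vertices, choose a large new label $j$. Embed its handles so that their cores miss the given ones and generate $H_n(Y,W)$. This is possible since $Y$ is $(n-1)$-connected and $n$-parallelizable. The complement $Y'$ of any system of handles containing these has $H_n(Y',\partial Y')=0$. So $Y'$ is a handlebody, and in particular split. This verifies (b), and the fibre has contractible realization.

Now let $X=\Phi(W)$ and $x\in\cA(X,0)$. Let $E(S)$ be the fibre of $\cA(\Phi(W_S),0)\to\cA(X,0)$ over $x$. By Lemma \ref{lem:fact},
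\[E(S)\simeq\fib\Big(\prod_{j\in S}\Map_{/X}(J_j,x)\longrightarrow\prod_{j\in S}\Omega^\infty\QF^{[1]}(J_j)\times\prod_{i<j\in S}\Omega^\infty\BF^{[1]}(J_i,J_j)\Big).\]
The matching map $E(S)\to\lim_{S'\subsetneq S}E(S')$ is thus an equivalence for $|S|\geq3$. For $|S|=2$ it is surjective on components by Observation \ref{obs}(a), and for $|S|=1$ by Lemma \ref{lem:split}(iii).

Replace $E$ by a Reedy fibrant diagram of Kan complexes with $E(\emptyset)=*$. The matching maps are then surjective in each simplicial degree $q$. It suffices to show, for each $q$, that the admissible elements of the sets $E(S)_q$ form a contractible semi-simplicial set.

Let $S_0$ be a finite set of labels. Choose a large $j\notin S_0$ and an element $y\in E(\{j\})_q$ for which $J_j\to H_0(x)$ is onto. By induction on $|S|$, the surjectivity of the matching maps provides, for all $S\subseteq S_0$ and $z\in E(S)_q$, an element $z*y\in E(S\cup\{j\})_q$ that restricts to $z$ and $y$, compatibly with restriction in $S$. Every restriction of $z*y$ that involves $j$ is a handlebody. So $z*y$ is admissible whenever $z$ is. This is a cone on the part with labels in $S_0$, and contractibility follows.
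\end{proof}

\subsection{Handles in the middle dimension}
We use handle theory to find embedded discs. Unlike the embedding theorems of Haefliger and Hudson used in \cite{HP}, it also applies for $n=3$.

\begin{lemma}\label{lem:discs}
Let $Y$ be a compact simply connected $(2n+1)$-manifold, and let $W\subseteq\partial Y$ be a compact simply connected submanifold of codimension zero. Suppose that $H_i(Y,W)=0$ for $i<n$. Then any finitely many classes in $H_{n+1}(Y,W)$ are represented by disjoint embedded discs.
\end{lemma}

\begin{proof}
The pair is $(n-1)$-connected and $n-1\leq\dim Y-4$. So $Y$ is obtained from $W\times I$ by attaching handles of index at least $n$ \cite[Theorem 3]{W2}. For each class, introduce a cancelling pair of handles of indices $n+1$ and $n+2$. Slide the first over the original $(n+1)$-handles until it represents a cycle in that class.

Its attaching sphere then has intersection number zero with the belt spheres of all $n$-handles. These spheres lie in a simply connected manifold of dimension $2n\geq6$. By the Whitney trick we can move the new attaching spheres off the belt spheres, keeping them disjoint. The new handles are now attached directly to $W\times I$, and their cores give the discs.
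\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:SD}]
In both complexes, call a finite set of vertices generic if the cores are pairwise transverse, also along the boundary, and have no triple points. As $n\geq 3$, this is the general position.

Consider $\mathbf S_\bullet$ first. For (a), let $x'$ be a close parallel copy of $x$ in general position. For (b), start from any vertex; one exists by Proposition \ref{prop:full}. All cores involved represent classes in $L$, so their intersection numbers vanish. Whitney discs can be chosen to avoid all other cores and intersection points, since $n\geq3$. The Whitney trick therefore isotopes our vertex off the cores of $\Sigma$.

Now consider $\mathbf D_\bullet(Y_\infty)$. Given finitely many vertices, there are $g$ summands $S^n\times S^{n+1}$ of $Y_\infty$ that they do not meet. Let $f_1,\dots,f_g$ be the classes of their $(n+1)$-spheres.

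For (a), take a close parallel copy of $x$ in general position. Tube its $i$-th disc to the sphere $f_i$, along an arc that misses all other cores. The resulting vertex $x'$ is disjoint from $x$, and from every vertex of $\Sigma$ that is disjoint from $x$. The summands $f_i$ ensure the condition on homology classes.

For (b), let $\Sigma$ be generic and let $C$ be the union of its cores. Replace $Y$ by a finite stage of $Y_\infty$ that contains $C$ and the $f_i$. Let $(Y',W')$ be the complement in $(Y,W)$ of an open regular neighbourhood of $C$. Both $Y'$ and $W'$ are simply connected, because $C$ has codimension $n\geq3$.

The space $C$ is a union of discs that meet in $1$-manifolds. By Mayer-Vietoris, $H^j(C)=0$ for $j\geq3$. Also $H^j(Y)=0$ for $j>n+1$. With $\Delta$ the disc $\partial Y\setminus\mathrm{int}(W)$, duality and excision give
\[H_i(Y',W')\cong H^{2n+1-i}(Y,C\sqcup\Delta).\]
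This vanishes for $i<n$. For $i=n+1$ it surjects onto $H^n(Y,\Delta)\cong H_{n+1}(Y,W)$, since $H^n(C)=0$.

Choose classes $z_i\in H_{n+1}(Y,W)$ with $\partial z_i=l_i$ that are supported away from the new summands. By Lemma \ref{lem:discs}, applied to $(Y',W')$, the classes $z_i+f_i$ are represented by disjoint discs that miss $C$. Thicken them to handles, with attaching map $b$. Then $Y$ factors through $T_b$, so $\Phi(T_b)$ is the type of $Y$, and $b\in\mathbf S_0$. These handles form the vertex required in (b). Lemma \ref{lem:cone} now applies to both complexes.
\end{proof}

\end{document}
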